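\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemme}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\N{\mathbb{N}}
\def\Ga{\Gamma}
\def\ga{\gamma}
\def\al{\alpha}
\def\si{\sigma}
\def\ep{\varepsilon}
\def\cO{\mathcal{O}}
\def\hH{\widehat H}
\def\sh{\mathrm{sh}}
\def\id{\mathrm{id}}
\def\bull{\hfill$\Box$\medskip}
\def\proof{\noindent{\bf Proof.\ }}

\begin{document}

\title[Higher Godbillon--Vey classes]{Higher Godbillon--Vey classes and the homotopy classification of $\Gamma_1$-structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the homotopy type of Haefliger's classifying space for the $C^1$ diffeomorphisms of the line whose log-derivative is H\"older of every exponent less than $\al$, up to a zero-dimensional devil's staircase. Exactly two homotopy groups are non-zero, both equal to $\R$. They lie in degrees $2$ and $2\lfloor1/\al\rfloor+1$. Thus, when $\al\le1/2$, the Godbillon--Vey class is replaced by a class of higher degree. In every case this class is a complete invariant, in all dimensions, of the structures whose class of degree two vanishes.
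\end{abstract}

\maketitle

\section{Introduction}

Let $\Ga$ be a pseudogroup of increasing diffeomorphisms between open subsets of $\R$. A {\it $\Ga$-structure} on a manifold $M$ is a cocycle with values in the germs of elements of $\Ga$. A co-oriented codimension-one foliation with transverse changes of charts in $\Ga$ is an example. Two structures are {\it homotopic} if they are the two ends of a structure on $M\times[0,1]$. A. Haefliger \cite{haef} identified the set of homotopy classes with $[M,B\Ga]$. In the usual regularity classes, the regularization theorems (see \cite{lm,meigniez}) lead back from these structures to foliations. What remains is to compute $B\Ga$.

In class $C^\infty$ this space is $2$-connected, and the Godbillon--Vey class maps its third homotopy group onto $\R$ (see \cite{mather1,thurston}). It is an old question whether the resulting map to $K(\R,3)$ is an equivalence; see \cite{morita,kmm} for related problems and recent work. In class $C^1$ the space is contractible, by a theorem of T. Tsuboi \cite{tsuboi1}. In between, the Godbillon--Vey class extends to the class $C^{1+\al}$ for $\al>1/2$ (see \cite{hk,tsuboi2}).

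We consider the following intermediate pseudogroups. A {\it staircase} is a continuous function which is locally constant off a closed set of Hausdorff dimension zero. Fix
$$0<\al\le1,\qquad m=\lfloor1/\al\rfloor .$$
From now on, $\Ga$ consists of the increasing $C^1$ diffeomorphisms $f$ such that
$$\log f'=u+v,$$
where $v$ is a staircase and $u$ is locally $\ga$-H\"older for every $\ga<\al$. A H\"older staircase is locally constant, as its image has dimension zero. So $u$ is determined by $f$ up to a locally constant function. We call it a {\it potential} of $f$. The pseudogroup $\Ga$ contains the increasing $C^{1+\al}$ diffeomorphisms.

\begin{thm}\label{main}
The group $\pi_i(B\Ga)$ is isomorphic to $\R$ for $i=2$ and $i=2m+1$. It vanishes for every other $i$.
\end{thm}

The group $\pi_2$ comes from the homomorphism $\mu(f)=u(+\infty)-u(-\infty)$, defined on compactly supported elements. It is the analogue of the homomorphism by which J. Mather \cite{mather3} showed that $\mathrm{Diff}^{1+bv}_c(\R)$ is not perfect. It corresponds to a real $2$-cocycle $c$ on $B\Ga$. We shall construct a cochain $b$, canonical up to a coboundary, with $\delta b=c^{m+1}$. Theorem \ref{main} has the following precise form.

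\begin{thm}\label{model}
The pair $(c,b)$ defines a weak equivalence from $B\Ga$ to the homotopy fiber of the cup power $K(\R,2)\to K(\R,2m+2)$.
\end{thm}

When $c=\delta\eta$ on $M$, we get a {\it higher Godbillon--Vey class}
$$GV_m=[c^m\eta-b]\in H^{2m+1}(M;\R).$$
This applies to every $C^{1+\al}$ structure. For a smooth structure, $GV_1$ is the usual class, up to normalization.

\begin{cor}\label{class}
{\rm 1)} For every manifold $M$, the class $GV_m$ is a bijection from the set of homotopy classes of $\Ga$-structures with $[c]=0$ onto $H^{2m+1}(M;\R)$.

{\rm 2)} The discrete group $\ker\mu$ has the integral homology of $K(\R,2m)$.
\end{cor}

All statements and proofs remain valid if the elements of $\Ga$ are also required to be $C^\infty$ off a closed set of Hausdorff dimension zero.

These results do not settle the $C^\infty$ question, because our homotopies use staircases in an essential way. Nor do we prove that $GV_m$ is non-zero on $C^{1+\al}$ structures when $m\ge2$.

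The closest earlier results are those of Tsuboi and P. Greenberg. Besides the $C^1$ theorem, Tsuboi \cite{tsuboi3} characterized the vanishing of the Godbillon--Vey number in dimension $3$, by means of limits of null-cobordant foliations. Greenberg \cite{greenberg} described the classifying spaces of piecewise defined pseudogroups and computed the piecewise linear one. A. Reznikov \cite{reznikov} constructed classes of high degree for groups of $C^{1+\al}$ circle diffeomorphisms; we have not compared them with $GV_m$. We know of no published complete computation for a pseudogroup which contains the smooth diffeomorphisms and carries the Godbillon--Vey class.

The proof is an induction on the degree, carried out for families. A cycle is cut into about $2^j$ pieces whose potentials have size about $2^{-j\al}$ (section \ref{sub}). Each piece yields an obstruction in the homotopy of a diffeomorphism group (section \ref{segal}). These obstructions can be added (section \ref{sums}). Since the sum does not depend on $j$, an infinite repetition shows that it vanishes (section \ref{tsuboi}). Section \ref{abelian} contains the computation which singles out the integer $m$, and section \ref{homotopy} concludes.

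\section{Subdivision and the characteristic map}\label{sub}

Chains and cochains are normalized unless otherwise stated. Products of cochains are cup products. The {\it length} of a chain is the sum of the absolute values of its coefficients.

Let $N$ be the nerve of the monoid of embeddings $[0,1]\to[0,1]$ which are restrictions of elements of $\Ga$. It is a model for $B\Ga$ (see the end of section \ref{segal}). An $n$-simplex $\si$ consists of embeddings $f_{ik}$, $0\le i\le k\le n$. Let $[\si]_\ga$ be the largest $\ga$-H\"older seminorm of their potentials, and $\Lambda(\si)$ their largest bi-Lipschitz constant.

Put $o=1/2$. For the $2$-simplex made of $f$ followed by $g$, set
$$c(f,g)=u_g(o)-u_g(f(o)).$$
If potentials are normalized to vanish at $o$, then $c(f,g)=u_{gf}-u_g\circ f-u_f$. So $c$ is a cocycle, and $|c(\si)|\le[\si]_\ga$. On $C^{1+\al}$ embeddings we have $c=\delta\eta$, with $\eta(f)=\log f'(o)$.

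Let $K\to N$ be a simplicial map. Consider the bisimplicial set of symbols $(\tau;J_0\subset\dots\subset J_l)$, where $\tau\in K_d$ and the $J_i$ are non-degenerate compact subintervals of $[0,1]$. These intervals sit at the first vertex of $\tau$: the face which deletes this vertex replaces them by their images under $f_{01}$. Let $D(K)$ be the diagonal and $\pi:D(K)\to K$ the projection. Define $\psi:D(K)\to N$ by
$$\psi(\tau;J_0\subset\dots\subset J_d)=(J_0\to f_{01}J_1\to\dots\to f_{0d}J_d),$$
each interval being identified affinely with $[0,1]$. The inclusions of these intervals in $[0,1]$ give a simplicial homotopy from $\psi$ to $D(K)\to K\to N$.

\begin{lemme}\label{cut}
For $j\ge0$ there are chain maps $s_j:C_*K\to C_*D(K)$ and homotopies $t_j$ such that
$$\pi s_j=\id,\qquad \partial t_j+t_j\partial=s_{j+1}-s_j .$$
For $\si\in K_n$, the chains $s_j\si$ and $t_j\si$ have length at most $C2^j$. Each of their simplices $\rho$ lies over a face of $\si$, possibly degenerate, and the intervals of $\psi\rho$ have lengths between $2^{-j}/C\Lambda(\si)^2$ and $C2^{-j}$. In particular,
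$$[\psi\rho]_\ga\le C2^{-j\ga}[\si]_\ga,\qquad\Lambda(\psi\rho)\le C\Lambda(\si)^3 .$$
The constants $C$ depend only on $n$.
\end{lemme}

\proof We work in the total complex of the bisimplicial set and apply the shuffle map at the end. Let $\lambda_\tau(J)=\sum_i|f_{0i}J|$, and call $\lambda_\tau(J_l)$ the {\it width} of a symbol. Faces do not increase the width.

Fix $\tau$ and $r>0$. Cut $[0,1]$ into cells whose $\lambda_\tau$-measures lie in $[2r,4r]$; take a single cell if the total measure is less than $2r$. An interval $J$ of measure at most $r$ meets the interiors of at most two cells. Let $\bar J$ be the union of those cells. The map $J\mapsto\bar J$ is monotone and $J\subset\bar J$. Its values lie in a poset whose nerve is a path. Use the prism between this map and the identity. A cycle over $\tau$ of degree $l\ge1$, length $L$ and width at most $r$ then bounds a chain of length at most $(l+1)L$ and width at most $8r$. For a reduced $0$-cycle one must also travel along the path, and the length is at most $CL(1+1/r)$.

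Now take a cycle of the total complex which is killed by $\pi$. Assume that its width is at most $C2^{-j}$, its length at most $C2^j$, and the length of its part in the row $l=0$ at most $C$. Fill its rows one after the other, from $l=0$ upward, with values of $r$ between $2^{-j}$ and $C'2^{-j}$. The filling obtained has width at most $C'2^{-j}$, length at most $C'2^j$, and no part in the row $l=0$.

Choose $J$ with $\lambda_\si(J)=2^{-j}$. By induction on $n$, let $s_j\si$ be $(\si;J)$ plus such a filling of $s_j\partial\si-\partial(\si;J)$. Let $t_j\si$ be such a filling of $s_{j+1}\si-s_j\si-t_j\partial\si$. Each interval has length at least $2^{-j}/C\Lambda(\si)$ when it is created, and afterwards it is only replaced by its image under some $f_{ik}$. \bull

Fix $\ga_0$ with $1/(m+1)<\ga_0<\al$. A real cochain $a$ on $N$ is {\it small} if $|a(\si)|\le C[\si]_{\ga_0}^{m+1}$ for some constant $C$. The next statement is a form of the sewing lemma (compare \cite{gubinelli}).

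\begin{lemme}\label{sew}
Every small cocycle $a$ is the coboundary of a small cochain.
\end{lemme}

\proof Take $K=N$. The simplicial homotopy above gives an operator $h$ with $\partial h+h\partial=\psi s_0-\id$, and $a\circ h$ is small. On $\si$, both $a\psi s_j$ and $a\psi t_j$ are bounded by $C2^{j(1-(m+1)\ga_0)}[\si]_{\ga_0}^{m+1}$. Hence $-a\circ h-\sum_ja\psi t_j$ converges to a small cochain. Its coboundary is $a-\lim a\psi s_j=a$. \bull

We fix a small cochain $b$ with $\delta b=c^{m+1}$. By the lemma it is unique up to a coboundary. Let $Y$ be the simplicial set whose $n$-simplices are the pairs $(c,b)$ of real cochains on $\Delta^n$, of degrees $2$ and $2m+1$, with $\delta c=0$ and $\delta b=c^{m+1}$. This is the homotopy fiber in theorem \ref{model}. We have defined the {\it characteristic map}
$$\chi:N\to Y.$$

Suppose $m=1$. On smooth embeddings, the Godbillon--Vey class is represented, up to normalization, by Thurston's cocycle
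$$\vartheta(f,g,h)=\int_{f(o)}^o(\log h'\circ g)\,d\log g'$$
(see \cite{cm}). Young's inequality for Stieltjes integrals shows that $c\eta-\vartheta$ is small. Its coboundary is $c^2$. Lemma \ref{sew} also holds for smooth embeddings, so $[\vartheta]=[c\eta-b]=GV_1$.

\section{Segal's construction for families}\label{segal}

An {\it index set} is a countable set $S$ with a function $\nu:S\to\,]0,1/2]$ tending to zero at infinity. For functions $x$ and $w>0$ on $S$, we write $x\lesssim w$ if
$$\text{for every }\ep>0\text{ there is }C_\ep\text{ such that }|x|\le C_\ep\,w\,\nu^{-\ep}.$$
These functions $x$ form a group $\cO(w)$. For instance $\log(1/\nu)\lesssim1$. If $T\to S$ has finite fibers, then $T$ is an index set by composition.

Let $N(S)$ be the simplicial set of families $(\si_s)$ of simplices of $N$ such that $\Lambda(\si)\lesssim1$ and $[\si]_\ga\lesssim\nu$ for all $\ga<\al$. Let $Y(S)$ consist of the families of simplices of $Y$ with $c\lesssim\nu$ and $b\lesssim\nu^{m+1}$. Its only non-zero homotopy groups are $\pi_2=\cO(\nu)$ and $\pi_{2m+1}=\cO(\nu^{m+1})$. We shall prove the following.

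\begin{thm}\label{family}
For every index set $S$, the map $\chi:N(S)\to Y(S)$ is a weak equivalence.
\end{thm}

When $S$ is a point the estimates are void, and this is theorem \ref{model}.

We often use the following fact.

\medskip
\noindent(F) {\it Given compact intervals $I,J$ and $a,a'>0$, there is a diffeomorphism $f:I\to J$ with zero potential and end slopes $a,a'$, such that}
$$|\log f'|\le2\max\bigl(|\log a|,\,|\log a'|,\,\bigl|\log(|J|/|I|)\bigr|\bigr).$$
Indeed, take $\log f'$ constant, except on two very short end intervals where it is a monotone staircase.

\medskip
Let $\ell\ge1$ be a function on $S$. The group $G_\ell(S)$ consists of the families $(g_s)$ of compactly supported elements of $\Ga$ which have compactly supported potentials $u_s$ and satisfy
$$\mathrm{rad}(g)\lesssim1,\qquad\Lambda(g)\lesssim1,\qquad[u]_\ga\lesssim\nu\ell^\ga\quad(\ga<\al).$$
Here $\mathrm{rad}(g_s)$ is the least $r$ such that $[-r,r]$ contains the support. The subgroup $G^\circ_\ell(S)$ is defined by the further condition that $\sup|\log g_s'|$ tends to zero at infinity in $S$. We omit $\ell$ when $\ell=1$.

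For $1\le r\lesssim1$, let $G_\ell(S;r)$ and $G^\circ_\ell(S;r)$ be the subgroups where $\mathrm{rad}(g)<r$ and $\mathrm{rad}(g)/r\to0$. They form directed systems which exhaust the two groups. By (F), in each of these subgroups the supports of finitely many elements can be displaced off themselves. So a commutator $[f,g]$ can be written $[[f,t],[g,t']]$, and the commutator subgroup is perfect. All plus constructions are taken with respect to the commutator subgroup. They commute with our directed unions and with finite products.

Any $g\in G_\ell(S)$ acts by conjugation on $G_\ell(S;r)$ as $[g,t]$ does, for a suitable displacing element $t$. Hence $BG_\ell(S)^+$ is a simple space.

Let $N^\sharp(S)$ be the nerve of the monoid of pairs $(f,u)$, where $f$ is a $1$-simplex of $N(S)$ and $u$ is a family of potentials with $\sup|u|\lesssim\nu$. Setting $\eta(f,u)=u(o)$ identifies its simplices with the pairs $(\si,\eta)$ such that $\delta\eta=c$ and $\eta\lesssim\nu$. So it is the homotopy fiber of $c:N(S)\to K(\cO(\nu),2)$.

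The next statement is Mather's theorem \cite{mather1} for families. The proof follows the method of G. Segal \cite{segal}.

\begin{prop}\label{mather}
There is a homology equivalence $BG(S)\to\Omega N^\sharp(S)$, natural under pullback of families. Hence $BG(S)^+\simeq\Omega N^\sharp(S)$. Moreover, $N(S)$ is simply connected and $c:\pi_2N(S)\to\cO(\nu)$ is onto.
\end{prop}

\proof In this proof an {\it interval} is a family $[a,a']$ with $a,\,a',\,1/(a'-a)\lesssim1$. A {\it neighborhood} is a $\delta$-neighborhood with $1/\delta\lesssim1$. Germs refer to such neighborhoods and include the potentials. Let $\mathcal J$ be the category of intervals in which a morphism $I\to J$ is the germ along $I$ of some $g\in G(S)$ with $gI\subset J$.

{\it Step 1: $B\mathcal J\simeq N^\sharp(S)$.} The monoid of pairs $(f,u)$ acts on the directed poset of intervals which have a neighborhood inside $[0,1]$. The category $\mathcal D$ of this action therefore has the homotopy type of $N^\sharp(S)$. Each $(f,u)$ extends to an element of $G(S)$: cut off $u$ linearly on unit collars, keeping $v$ constant there, and then use (F). This gives a functor $\mathcal D\to\mathcal J$.

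Its comma category under $I$ is cofiltered. Indeed, let $a_\delta$ map the $\delta$-neighborhood of $I$ affinely onto $[0,1]$. For small $\delta$, the object $(a_\delta I,a_\delta)$ maps by $ga_\delta^{-1}$ to any given object $(J,g)$. Two parallel arrows out of $(J,g)$ agree on it when $\delta$ is small enough. Quillen's theorem A \cite{quillen} applies.

{\it Step 2.} Define $\mathcal J'$ like $\mathcal J$, but with germs along $]-\infty,\max I]$. It is cofibered, with directed fibers, over the corresponding category of half-lines. The latter is cofiltered, since every morphism is the identity near $-\infty$. So $B\mathcal J'$ is contractible.

{\it Step 3.} Let $\rho:\mathcal J'\to\mathcal J$ be the restriction functor. In the comma category $I\backslash\rho$, the endomorphisms of $(I,\id)$ form the group $G_I$ of elements of $G(S)$ supported to the left of a neighborhood of $I$. The arrows from $(I,\id)$ to any object form a $G_I$-torsor. By theorem A, $B(I\backslash\rho)\simeq BG_I$. The germ $I'\to I$ of $g$ induces the homomorphism $h\mapsto g^{-1}hg$ from $G_I$ to $G_{I'}$.

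By (F), any finitely generated subgroup of $G(S)$ can be conjugated into $G_I$ by an element which centralizes a given finitely generated subgroup of $G_I$. So $G_I\to G(S)$ is a homology equivalence, and so are the homomorphisms $G_I\to G_{I'}$. The homological form of theorem B (see \cite[IV.5]{gj}) now says that $BG_I$ maps by a homology equivalence to the homotopy fiber of $B\rho$, which is $\Omega B\mathcal J$. Take $I=[0,1]$. \bull

When $S$ is a point, step 1 can be repeated without potentials. It also applies with the monoid replaced by the category of all open intervals and their $\Ga$-embeddings. The latter is a model for $B\Ga$ by \cite{segal,moerdijk}. This justifies the identification $N\simeq B\Ga$.

\section{Sums}\label{sums}

Fix $n\ge2$ and put $A_\ell(S)=\pi_{n-1}BG_\ell(S)^+$. By proposition \ref{mather}, $A(S)$ is the subgroup of $\pi_nN(S)$ on which $c$ vanishes.

In this section, $B_\ell(S)$ denotes either $A_\ell(S)$ or the relative group $H_d(G_\ell(S),G^\circ_\ell(S))$. In the second case we assume that the relative homology vanishes in degrees less than $d$, for all $S$ and $\ell$. In both cases:
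\begin{itemize}
\item[(a)] $B_\ell(S)$ is the colimit of the corresponding groups for the subgroups of radius $r$;
\item[(b)] $B_\ell(S_0\sqcup S_1)=B_\ell(S_0)\oplus B_\ell(S_1)$;
\item[(c)] conjugation by a family of translations of size $\lesssim1$ acts trivially.
\end{itemize}
For the relative group, (b) is the K\"unneth formula. For (c), note that on a subgroup of radius $r$ the translations act as an element of $G^\circ_\ell(S)$, by (F).

Let $k\ge1$ be a function on $S$ bounded by a power of $1/\nu$. Let $T\to S$ have fibers of cardinality $\lesssim k$. Given $x\in B_\ell(T)$, choose a radius $r=r(s)$ in which $x$ is defined, with values powers of $2$. Choose $a:T\to\N$ injective on the fibers, with $a\lesssim k$. Put
$$J_a(g)_s=\prod_{t\in T_s}e_tg_te_t^{-1},\qquad e_t(y)=\frac{y+2r\,a(t)}{k}.$$
The factors have disjoint supports. Thus $J_a$ is a homomorphism from $G_\ell(T;r)$ to $G_{k\ell}(S)$, and it respects the subgroups $G^\circ$.

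\begin{lemme}\label{sum}
The class $\Sigma x=J_a(x)\in B_{k\ell}(S)$ depends neither on $a$ nor on $r$.
\end{lemme}

\proof Enlarging $r$ amounts to changing $a$, so we compare two choices $a,a'$. By (b) and (c), $J_a(x)=J_{a'}(x)$ whenever $T$ has a finite partition such that, on each part, $a'-a$ depends only on $s$.

Choose $p(s)\ge1$ with $a,a'<2^p\lesssim k$; then $p\lesssim1$. By a theorem of V. Bene\v s \cite{benes}, every permutation of $\{0,1\}^p$ is a product of $2p-1$ permutations, each of which changes only one prescribed coordinate. So there are fiberwise injections $a=a_0,a_1,\dots,a_{2p}=a'$ such that $a_{i+1}-a_i$ takes its values in $\{0,\pm2^{q(s,i)}\}$ for some exponent $q(s,i)$.

Let $U=\{(s,i):0\le i\le2p(s)\}$, with subsets $U^-=\{i<2p\}$ and $U^+=\{i>0\}$. Together the $a_i$ define a class $y\in B_{k\ell}(U)$, whose end values are $y_0=J_a(x)$ and $y_{2p}=J_{a'}(x)$. By the first paragraph, $y|U^-$ and $y|U^+$ correspond under $i\mapsto i+1$.

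Apply the juxtaposition $J$ for $U\to S$, with positions $i$ and with $1$ in place of $k$. By (b) and (c),
$$y_0+J(y|U^+)=J(y)=J(y|U^-)+y_{2p},\qquad J(y|U^+)=J(y|U^-).$$
Hence $y_0=y_{2p}$. \bull

We now introduce the homology theory to which these sums belong. Let $\mathcal C$ be the category of non-empty sets over $S$ with finite fibers. Let $M(T)$ be the group of functions $w:T\to\Z$ with $\sum_{T_s}|w|\lesssim k$. It is covariant in $T$. For a presheaf $F$ of abelian groups on $\mathcal C$, or a non-negative complex of them, put
$$\hH_*(F)=\mathrm{Tor}^{\mathcal C}_*(F,M).$$
We call $k$ the {\it weight}. These groups have long exact sequences, commute with filtered colimits, and are invariant under objectwise quasi-isomorphisms. If $H_i(F)=0$ for $i<d$, then $\hH_d(F)=H_d(F)\otimes_{\mathcal C}M$. The free presheaf $\Z[T]$ on an object $T$ has $\hH_*=M(T)$, in degree zero.

For a simplicial presheaf $Z$, we write $\hH_*(Z)=\hH_*(C_*Z)$. Suppose that $Z(T)$ consists of families of simplices subject to estimates, as for $N(T)$ or $BG^\circ_\ell(T)$. Each $Z_d$ is then a directed union of representable presheaves: a family factors through its image in the product of $S$ with the set of all simplices. So $C_dZ$ is flat. Therefore {\it $\hH_*(Z)$ is the homology of the complex of families of chains $(z_s)$, of length $\lesssim k$, whose simplices together satisfy the estimates.}

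Let $x\in B_\ell(T)$ and $w\in M(T)$, with $w\ge0$. Pull $x$ back to the set in which each $t$ is repeated $w(t)$ times, and take its sum. By (b) and lemma \ref{sum}, the result is additive in $x$ and in $w$, and compatible with the morphisms of $\mathcal C$. We obtain a homomorphism
$$\Sigma:B_\ell\otimes_{\mathcal C}M\to B_{k\ell}(S).$$

\section{Infinite repetition in class $C^1$}\label{tsuboi}

Infinitely many diffeomorphisms can be juxtaposed in class $C^1$ only if their slopes tend to $1$. We arrange this by subdivision, in the spirit of \cite{tsuboi1}.

\begin{prop}\label{slopes}
The inclusion $G^\circ_\ell(S)\subset G_\ell(S)$ is a homology equivalence. It induces a weak equivalence of plus constructions.
\end{prop}

\proof The space $BG^\circ_\ell(S)^+$ is simple for the same reason as $BG_\ell(S)^+$, so the first assertion implies the second. Assume that the relative homology vanishes in degrees less than $d$, for all $S$ and $\ell$. Let $B_\ell$ be the relative group in degree $d$. We use the weight $k=1$.

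Enlarge the two groups to $\bar G$ and $\bar G^\circ$ by allowing $g_s$ to be a translation, instead of the identity, to the right of $[-r,r]$ for some $r\lesssim1$. Both are extensions of $\cO(1)$ by the original groups. By (F), this quotient acts trivially on the homology of the original pair. So the first possibly non-zero relative homology of $(\bar G,\bar G^\circ)$ is again $B_\ell$, and
$$\hH_d(B\bar G,B\bar G^\circ)=B_\ell\otimes_{\mathcal C}M.$$

Use unnormalized chains, and write a simplex as $(g_0,\dots,g_q)$ modulo right translation. For $t\in\Delta^q$, let $g_t$ be the identity near $-\infty$, with
$$\log g_t'=\sum t_i\log g_i' .$$
This construction commutes with faces and with right translations. It preserves the estimates which define $\bar G$ and $\bar G^\circ$, uniformly in $t$. So it defines barycentric subdivision, with its usual chain homotopy, for both groups.

Normalize $g_0=\id$. Then $|\log g_i'|\le C\log(1/\nu)$, whence
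$$|\log(g_tg_{t'}^{-1})'|\le C\,|t-t'|\,\log(1/\nu).$$
Subdivide the member of index $s$ until the mesh is less than $\log(1/\nu(s))^{-2}$. The resulting simplices lie in $\bar G^\circ$. Their number, and the length of the homotopy, are bounded by a constant times a power of $\log(1/\nu)$.

Thus $x\otimes1=0$ in $B_\ell\otimes_{\mathcal C}M$ for every $x\in B_\ell(S)$. Hence $x=\Sigma(x\otimes1)=0$. \bull

From now on we put
$$S'=S\times\N,\qquad\nu(s,j)=2^{-j\al}\nu(s).$$
We call $j$ the {\it level} and identify $S$ with the level $0$. The {\it shift} $\sh$ moves the member of index $(s,j)$ of a family to the index $(s,j+1)$, and leaves the level $0$ trivial.

\begin{prop}\label{swindle}
Let $x_0\in A(S)\subset A_{2^j}(S')$. If $x_0=x-\sh\,x$ for some $x\in A_{2^j}(S')$, then $x_0=0$.
\end{prop}

\proof By proposition \ref{slopes}, the classes and their relation lift to the group $\pi_{n-1}BG^\circ_{2^j}(S';r)^+$, for some radius $r$. We may take $r=\inf_{0<\ep\le1}C_\ep\nu^{-\ep}$, since such functions are cofinal. Then $\log r$ is a concave, non-decreasing, sublinear function of $\log(1/\nu)$, with slope at most $1$. So the ratio $r(s,j+1)/r(s,j)$ lies in $[1,2]$, and it tends to $1$ as $j\to\infty$. In particular the shift preserves $G^\circ_{2^j}(S';r)$.

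Let $I_j=[1/(2j+3),1/(2j+2)]$. Let $e_{s,j}$ be the increasing affine map from $[-r(s,j),r(s,j)]$ onto $I_j$. Put
$$\Xi(g)_s=\prod_je_{s,j}\,g_{s,j}\,e_{s,j}^{-1}.$$
This diffeomorphism is $C^1$ at $0$, because $\sup|\log g_{s,j}'|\to0$. Its slopes are uniformly bounded. For $\ga\le\al(1-\ep)$, the $\ga$-seminorm of its potential is at most
$$C\sup_j\bigl((j+1)^2r(s,j)\bigr)^\ga[u_{s,j}]_\ga\le C_\ep\sup_j2^{j\ga}\nu(s,j)^{1-\ep}=C_\ep\,\nu(s)^{1-\ep}.$$
The exceptional sets of the staircases, together with $0$, form a closed set of dimension zero. Thus $\Xi$ is a homomorphism to $G(S)$.

Define $\phi_s=e_{s,j+1}e_{s,j}^{-1}$ on $I_j$, and $\phi_s=\id$ outside $[0,1]$. Fill the gaps by (F). All the slopes and ratios of lengths involved are bounded above and below, and tend to $1$ as $j\to\infty$. So $\phi\in G(S)$, with zero potential, and $\Xi\circ\sh=\phi\,\Xi\,\phi^{-1}$. It follows that $\Xi(x_0)=\Xi(x)-\Xi(\sh\,x)=0$.

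On the level $0$, the map $\Xi$ is conjugation by $e_{s,0}$. By (F) it is also conjugation by an element of $G(S)$. Hence $\Xi(x_0)=x_0$. \bull

\section{The abelian model}\label{abelian}

In this section and the next, $\hH$ is taken over $S'$ with the weight $2^j$. Raising the levels of an object $T$ by one changes neither $M(T)$ nor any estimate on $T$. So $\sh$ acts on $\hH$ of the presheaves defined by such estimates, compatibly with their natural maps. On families of chains it is the shift.

Let $P(T)$ be the ring of real functions on $T$ bounded by a power of $1/\nu$. Let $X(T)$ be the simplicial set of pairs $(\eta,\beta)$ of $P(T)$-valued cochains on the standard simplices, of degrees $1$ and $2m$, such that
$$c:=\delta\eta\lesssim\nu,\qquad b:=c^m\eta-\delta\beta\lesssim\nu^{m+1}.$$
It maps to $Y(T)$.

\begin{prop}\label{X}
For $i\ge1$, the operator $1-\sh$ is bijective on $\hH_i(X)$.
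\end{prop}

Let $E\subset P$ be the presheaf of integer-valued functions. The use of digits and telescoping in the next lemma is borrowed from the work of D. Clausen and P. Scholze on completed tensor products (see \cite{cs}).

\begin{lemme}\label{digits}
For $q\ge1$, the groups $\hH_*(E^{\otimes q})$ are concentrated in degree zero. The map
$$x_1\otimes\dots\otimes x_q\otimes w\longmapsto\sum_{\rm fibers}w\,x_1\cdots x_q$$
identifies $\hH_0(E^{\otimes q})$ with $E(S')$.
\end{lemme}

\proof Say that a presheaf is {\it locally zero} if each of its sections vanishes on the parts of some finite partition. Such a presheaf is a quotient of a sum of presheaves $\Z[T]/\bigoplus\Z[T_i]$, where $T=\bigsqcup T_i$. These have $\hH_*=0$, and the kernel is again locally zero. By dimension shifting, every locally zero presheaf has $\hH_*=0$.

Let $\mathcal A(T)$ be the monoid of functions $a:T\to\N$ bounded by a multiple of $\log(1/\nu)$. Write the elements of its monoid ring as sums of monomials $\pm z^a$. Let $\mathcal L$ be the two-term complex given by multiplication by $z-2$ on this ring; its differential is injective. Let $E_0\subset E$ consist of the functions whose values are sums of a bounded number of terms $\pm2^a$.

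Evaluation at $z=2$ maps $H_0(\mathcal L)$ to $E_0$, with locally zero cokernel. Its kernel is locally zero too. Indeed, take a relation $\sum n_i2^{a_i}=0$. After a finite partition we may collect equal exponents and assume that $a_1$ is the strictly smallest one. Then $n_1$ is even. Replacing $2z^{a_1}$ by $z^{a_1+1}$ decreases $\sum|n_i|$, and we conclude by induction.

Let $Q=E/E_0$. We claim that $\hH_*(Q\otimes W)=0$ for every presheaf $W$. The truncation $\tau_a(x)=2^a\lfloor x/2^a\rfloor$ is additive up to $0$ or $2^a$. So it preserves $E_0$ and induces an endomorphism of $Q$. We have $\tau_0=\id$, and $\tau_a=\tau_{a+1}$ on $Q$ for every $a\in\mathcal A(T)$.

Let $Q'\subset Q$ be the image of the functions bounded by a multiple of a fixed power of $1/\nu$. Then $\tau_L$ vanishes on $Q'$ for some $L\in\mathcal A(S')$. Let $U=\{(s',a):0\le a\le L(s')\}$. The truncations define a morphism $Q'\otimes W\otimes\Z[U]\to Q\otimes W$.

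Since $L\lesssim1$, pullback maps $M(T)$ to $M(T\times_{S'}U)$. Applied to a free resolution, this gives a transfer $\hH_*(F)\to\hH_*(F\otimes\Z[U])$. The transfer is additive under partitions of $U$ and invariant under bijections. Compose it with the truncations. The subsets $\{a<L\}$ and $\{a>0\}$ give the same map, so $\tau_0$ and $\tau_L$ induce the same map on $\hH_*$. Hence $Q'\otimes W\to Q\otimes W$ induces zero. The claim follows by passing to the colimit over $Q'$.

Thus $\mathcal L\otimes W\to E\otimes W$ induces an isomorphism on $\hH_*$ for every torsion-free $W$. So does $\mathcal L^{\otimes q}\to E^{\otimes q}$. The terms of $\mathcal L^{\otimes q}$ are flat. Its tensor product with $M$ is the Koszul complex of $z_1-2,\dots,z_q-2$ on the module of families of integer polynomials of degree at most $C\log(1/\nu)$ and of $\ell^1$-norm $\lesssim2^j$.

Exact division by $z_i-z_1$ multiplies the norm at most by the degree. Exact division by $z_1-2$ does not increase it. So the equivalent sequence $z_q-z_1,\dots,z_2-z_1,z_1-2$ is regular, and the quotient embeds in $E(S')$ by evaluation at $2$. Binary expansion shows that this embedding is onto. \bull

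\noindent{\bf Proof of \ref{X}.} For $1\le i\le m$, the cochain $c^{i-1}\eta$ has coboundary $c^i\lesssim\nu^i$. So these cochains define a chain map on reduced chains,
$$\theta:\widetilde C_*X\to\bigoplus_{i=1}^m\bigl(P/\cO(\nu^i)\bigr)[2i-1],$$
where the bracket indicates the degree. We first prove that $\theta$ is an {\it equivalence}, meaning that it induces an isomorphism on $\hH_*$.

{\it Step 1.} For rings $R\subset R'$, let $X(R',R)$ consist of the pairs $(\eta,\beta)$ with coefficients in $R'$ for which $(c,b)$ has coefficients in $R$. Let $Y(R)$ be defined like $Y$, with coefficients in $R$. Over a simplex $(c,b)$ of $Y(R)$, choose a lift $(\eta_0,\beta_0)$ with coefficients in $R$. All the lifts are
$$(\eta_0+\eta',\ \beta_0+c^{m-1}\eta_0\eta'+\beta'),$$
where $\eta'$ and $\beta'$ are cocycles. So $X(R',R)\to Y(R)$ is a fiber bundle with fiber $K(R',1)\times K(R',2m)$, and its trivializations are natural in $R'$.

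The space $X(R',R')$ is contractible. Hence $X(R',R)$ is the homotopy fiber of $Y(R)\to Y(R')$. It is connected, and its only homotopy groups are two copies of $R'/R$, in degrees $1$ and $2m$.

{\it Step 2.} Let $P_0\subset P$ be the ring of bounded functions. The presheaf $X$ is the directed union, over the functions $1\le L\lesssim1$ on $S'$, of the subpresheaves where $c\in L\nu P_0$ and $b\in(L\nu)^{m+1}P_0$. Rescaling $\eta$ and $\beta$ identifies each of them with $X(P,P_0)$.

Put $V=E\otimes\Q$. The ring $V_0=V\cap P_0$ consists of the rational-valued functions with finitely many values, and $V/V_0=P/P_0$. By step 1, $X(V,V_0)\to X(P,P_0)$ is a weak equivalence. The inclusions $\Q\subset V_0$ and $C_*X(V,\Q)\subset C_*X(V,V_0)$ have locally zero cokernels. So it is enough to treat $X(V,\Q)$, with target $\bigoplus_i(V/\Q)[2i-1]$.

{\it Step 3.} Let $\mathcal K(R')$ be the kernel of $C_*X(R',\Q)\to C_*Y(\Q)$. We claim that both maps
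$$\mathcal K(V)\longrightarrow\mathcal K(V)\otimes V\longleftarrow\mathcal K(\Q)\otimes V$$
are equivalences. Filter by the skeleta of the constant base $Y(\Q)$. It then suffices to check the corresponding statement for the reduced homology of the fiber. This homology is the sum of the presheaves $\bigwedge^aV\otimes\mathrm{Sym}^eV$ with $a+e\ge1$, which are direct summands of tensor powers of $V$.

By lemma \ref{digits}, multiplication $V^{\otimes q}\to V$ is an equivalence, so the symmetric group acts trivially on $\hH_*(V^{\otimes q})$. For $a\ge2$, the three terms therefore have $\hH_*=0$. For $a\le1$, multiplication maps all three to $V$ by compatible equivalences. This proves the claim.

Now $X(\Q,\Q)$ is contractible and $Y(\Q)$ is the rationalization of $\mathbb{CP}^m$. So the cochains $c^{i-1}\eta$ give a quasi-isomorphism $\mathcal K(\Q)\to\bigoplus_i\Q[2i-1]$. They also give a chain map $\mathcal K(V)\to\bigoplus_iV[2i-1]$, which extends linearly to $\mathcal K(V)\otimes V$. By the claim it is an equivalence. Finally, $\widetilde C_*X(V,\Q)$ is quasi-isomorphic to
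$$C_*X(V,\Q)/C_*X(\Q,\Q)=\mathcal K(V)/\mathcal K(\Q).$$
Hence $\theta$ is an equivalence.

{\it Step 4.} The constant presheaf $\Z$ is free on the object $S'$. With lemma \ref{digits}, this shows that $\hH_*(V/\Q)$ is $P(S')/\cO(2^j)$, in degree zero. Undoing step 2, we find that $\hH_*(X)$ vanishes in positive degrees, except for
$$\hH_{2i-1}(X)=P(S')/\cO(2^j\nu^i),\qquad1\le i\le m.$$
The isomorphism is evaluation of $c^{i-1}\eta$, so it commutes with $\sh$.

On $P(S')$, the inverse of $1-\sh$ is summation over the levels up to $j$. Since $i\al\le m\al\le1$, the function $2^j\nu(s,j)^i$ is non-decreasing in $j$. Also $j+1\lesssim1$. So this inverse preserves $\cO(2^j\nu^i)$. \bull

\section{Homotopy of $\Ga$-structures}\label{homotopy}

We prove theorem \ref{family}. By proposition \ref{mather}, the map $\chi:N(S)\to Y(S)$ is $2$-connected. Let $n\ge2$ and assume that $\chi$ is $n$-connected for every index set. The two lemmas below show that it is $(n+1)$-connected.

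\begin{lemme}\label{inj}
The map $\chi$ is injective on $\pi_n$.
\end{lemme}

\proof Put $\widetilde N(T)=N(T)\times_{Y(T)}X(T)$. By step 1 of the preceding proof, after rescaling by $\nu$, the map $X(T)\to Y(T)$ is a fibration with connected total space. So $\widetilde N\to X$ has the same homotopy fiber as $\chi$. Let $\mathcal R$ be the cone of $C_*\widetilde N\to C_*X$. Its homology vanishes in degrees at most $n$. Hence $\hH_{n+1}(\mathcal R)=H_{n+1}(\mathcal R)\otimes_{\mathcal C}M$.

The relative Hurewicz theorem gives a natural map
$$e:H_{n+1}(\mathcal R)\to H_{n+1}(Y,N)=\pi_{n+1}(Y,N)\to\pi_nN.$$
Its image is $\ker\chi_*\subset A$, because $\pi_{n+1}(X,\widetilde N)=\pi_{n+1}(Y,N)$. Composing with $\Sigma$, we get
$$\Phi:\hH_{n+1}(\mathcal R)\to A_{2^j}(S').$$
Raising the levels only changes a juxtaposition by the homothety of ratio $1/2$, which acts trivially by (F). So $\Phi$ commutes with $\sh$.

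Let $x_0\in\ker\chi_*\subset A(S)$. Write $x_0=e(\zeta)$ with $\zeta\in H_{n+1}(\mathcal R(S))$. Viewing $S$ as the level $0$, we obtain $\hat\zeta=\zeta\otimes1\in\hH_{n+1}(\mathcal R)$, with $\Phi\hat\zeta=x_0$. By proposition \ref{swindle}, it is enough to show that $\hat\zeta$ lies in the image of $1-\sh$.

Let $(z_s)$ be a cycle of $\widetilde N(S)$ representing $\partial\zeta$. Let $K$ be the value of $\widetilde N$ on a one-point index set. We lift to $K$ the homotopy $D(K)\times\Delta^1\to N$ of section \ref{sub}, starting from the end where the lift $\pi$ is given. Let $\varrho$ be the retraction onto that end. Let $\Theta$ be the standard chain homotopy with $\partial\Theta+\Theta\partial=\id-\varrho$, which vanishes on that end. The lift is
$$\tilde\eta=\varrho^*\eta+c\circ\Theta,\qquad\tilde\beta=\varrho^*\beta+(c^m\tilde\eta-b)\circ\Theta.$$
Let $\tilde\psi:D(K)\to K$ be its other end. Over the simplices of $z_s$, the values of $\tilde\eta$ and $\tilde\beta$ are bounded by a fixed power of $1/\nu(s)$.

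The chains $\tilde\psi s_jz_s$ and $\tilde\psi t_jz_s$ have length at most $C2^j$. By lemma \ref{cut}, their simplices have bi-Lipschitz constants $\lesssim1$. Their $\ga$-seminorms are at most $C_{\ga',\ep}2^{-j\ga'}\nu(s)^{1-\ep}$, for all $\ga\le\ga'<\al$ and $\ep>0$; so they are $\lesssim\nu(s,j)$. Therefore the cycles $\tilde\psi s_jz_s$ define a class $\kappa\in\hH_n(\widetilde N)$. Using the $t_j$, and the lifted homotopy on the level $0$, we obtain
$$\partial\hat\zeta=(1-\sh)\kappa.$$

Consider the exact sequence
$$\hH_{n+1}(X)\to\hH_{n+1}(\mathcal R)\xrightarrow{\ \partial\ }\hH_n(\widetilde N)\to\hH_n(X).$$
The image of $\kappa$ in $\hH_n(X)$ is killed by $1-\sh$, so it vanishes by proposition \ref{X}. Write $\kappa=\partial\kappa'$. Then $\hat\zeta-(1-\sh)\kappa'$ comes from $\hH_{n+1}(X)$, where $1-\sh$ is onto. So $\hat\zeta$ lies in the image of $1-\sh$. \bull

\begin{lemme}
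The map $\chi$ is surjective on $\pi_{n+1}$.
\end{lemme}

\proof There is nothing to prove unless $n=2m$. In that case, lemma \ref{inj} and the induction hypothesis give $\pi_2N(S)=\cO(\nu)$, and $\pi_iN(S)=0$ for $2<i\le2m$. So, for each $a\in\cO(\nu)$, there is a map $\mathbb{CP}^m\to N(S)$ on which $c$ is $a$ times the generator.

Compose it with the Hopf map $S^{2m+1}\to\mathbb{CP}^m$. The image of this class in $\pi_{2m+1}Y(S)$ is the obstruction to extending $\mathbb{CP}^m\to Y(S)$ over $\mathbb{CP}^{m+1}$, namely $\pm a^{m+1}$. Every non-negative element of $\cO(\nu^{m+1})$ has the form $a^{m+1}$, and these elements generate the group. \bull

This finishes the proof of theorem \ref{family}, and hence of theorems \ref{main} and \ref{model}.

\medskip
\noindent{\bf Proof of \ref{class}.} The homotopy fiber of $c:Y\to K(\R,2)$ consists of the pairs $(\eta,b)$ with $\delta b=(\delta\eta)^{m+1}$. The cocycle $c^m\eta-b$ identifies it with $K(\R,2m+1)$. So the classes in $[M,Y]$ with $[c]=0$ form the cokernel of the map $H^1(M;\R)\to H^{2m+1}(M;\R)$ obtained by looping $c^{m+1}$. This map is zero, since looping kills cup products. This proves 1).

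By theorem \ref{model}, $N^\sharp$ is a $K(\R,2m+1)$ when $S$ is a point. In that case $G(S)=\ker\mu$, and 2) follows from proposition \ref{mather}. \bull

\end{document}
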